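\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Main}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ol}{\overline}
\newcommand{\te}{\tilde{e}}
\newcommand{\tf}{\tilde{f}}
\newcommand{\normsq}[1]{\lVert #1\rVert^2}
\newcommand{\qbinom}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\title[Existence of KR crystals via complementary series]
{Existence of Kirillov--Reshetikhin crystals\\ via complementary series}
\author{Claude}
\date{Autonomous unpublished manuscript}
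\keywords{affine quantum group, Kirillov--Reshetikhin crystal, crystal pseudobase, polarization}
\subjclass[2020]{17B37, 17B67, 17B10}

\begin{document}

\begin{abstract}
We give a short proof, uniform in the type and in the node, that Kirillov--Reshetikhin modules have crystal pseudobases.
This recovers the theorem of Naoi and Scrimshaw on near adjoint nodes in types $E_{6,7,8}^{(1)}$, $F_4^{(1)}$ and $E_6^{(2)}$, and also covers the nodes that they left open.
The proof deforms the invariant form on the tensor square of the module, and does not use the classical decomposition.
\end{abstract}

\maketitle

\section{Introduction}

The Kirillov--Reshetikhin (KR) modules $W^{r,\ell}$ are finite-dimensional simple modules over the quantum affine algebra $U_q'(\fg)$ of an affine Kac--Moody algebra $\fg$.
They are indexed by a node $r\neq 0$ of the Dynkin diagram and a positive integer $\ell$, and their characters are well understood \cite{Nak03,Her06,Her10}.
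Hatayama \textit{et al.}\ conjectured that they have crystal bases \cite{HKOTY,HKOTT}.
We study the form of this conjecture that asks for a crystal pseudobase, in which the basis vectors are specified only up to sign.

Kashiwara settled the case $\ell=1$ \cite{Kas02}.
For general $\ell$, pseudobases were obtained by Okado and Schilling in nonexceptional types \cite{OS08}, by Naoi in types $G_2^{(1)}$ and $D_4^{(3)}$ \cite{Nao18}, and by Biswal and Scrimshaw when the restriction to the classical subalgebra is multiplicity free \cite{BS20}.
Naoi and Scrimshaw \cite{NS} then treated the \textit{near adjoint} node, the node at distance $2$ from $0$, in types $E_{6,7,8}^{(1)}$, $F_4^{(1)}$ and $E_6^{(2)}$.
More recently, Jang and Scrimshaw \cite{JS26} gave a uniform realization of the crystals for nodes in the orbit of $0$, and they record a uniform construction and proof for all nodes as an open problem.

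Our purpose is to give a simpler proof of the theorem of \cite{NS}.
The position of the node plays no role in it, so we prove the following statement.

\begin{Main}\label{Thm:Main}
Let $\fg$ be an affine Kac--Moody algebra not of type $A_{2n}^{(2)}$.
For every node $r\neq0$ and every $\ell\in\Z_{>0}$, the KR module $W^{r,\ell}$ has a crystal pseudobase.
\end{Main}

Taking $r$ to be the near adjoint node gives \cite[Theorem 1]{NS}.
Since type $A_{2n}^{(2)}$ is covered by \cite{OS08}, it follows that every KR module has a crystal pseudobase.
We do not address the removal of the signs or the perfectness of the crystals.

The papers \cite{OS08,Nao18,BS20,NS} apply a criterion of Kang \textit{et al.}\ \cite{KKMMNN}.
It requires the classical decomposition of $W^{r,\ell}$, one vector for each summand, and estimates for the values of an invariant form on these vectors.
These estimates occupy most of \cite{NS}.
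We replace all of this by two observations on the modules
\[ M(x)=W^{r,\ell}_x\otimes W^{r,\ell}_{1/x}, \]
where the subscripts are spectral parameters.

First, let $q$ be a small positive real number, and suppose that the form on $W^{r,\ell}$ is positive definite.
As $x$ decreases from $1$, the invariant form on $M(x)$ stays positive definite as long as $M(x)$ is simple; such a family is called a complementary series.
At the end of the series we find $W^{r,\ell+1}\otimes W^{r,\ell-1}$, and this gives positivity for $W^{r,\ell+1}$.

Second, positivity provides a crystal lattice, and the vectors that the Kashiwara operators produce from the top vector are orthonormal up to sign at $q=0$.
If they did not span, then some product of reflection operators on $M(1/2)$ would have an eigenvalue off the unit circle.
This is impossible, because these operators are isometries.

The first argument is an adaptation of Tadi\'c's induction for the unitarity of Speh representations of $p$-adic $GL_n$ \cite{Tad86} (see also \cite{Bad14}).
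The passage from a positive form to a crystal lattice, and the use of integrality, come from \cite{KKMMNN}.
The use of weights of maximal length to prove connectedness goes back to Akasaka and Kashiwara \cite{AK97}.
Apart from the standard construction of $W^{r,\ell}$ and its form, our input is the positivity for $\ell=1$ and a basic lemma on the $q$-characters of KR modules.

Section~\ref{Section:pre} states the results that we quote and gives a criterion for the existence of a pseudobase.
In Subsection~\ref{Subsection:three} the theorem is reduced to three statements (P1)--(P3).
After two lemmas on tensor products in Subsection~\ref{Subsection:tensor}, they are proved in Subsections~\ref{Subsection:P12} and~\ref{Subsection:P3}.

\section{Preliminaries}\label{Section:pre}

\subsection{Quantum affine algebra}\label{Subsection:QAA}

We use the conventions of \cite{NS}.
Let $\fg$ be as in Theorem~\ref{Thm:Main}, with index set $I$, the node $0$ chosen as in \cite{Kac}, and $I_0=I\setminus\{0\}$.
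We write $\alpha_i$, $h_i$ and $s_i$ for the simple roots, coroots and reflections, $P$ for the weight lattice, and $\cW$ for the Weyl group.
The invariant form is normalized by $(\alpha_0,\alpha_0)=2$.
The coefficient of $\alpha_0$ in the null root $\delta$ is $1$.

Let $P_0=\bigoplus_{i\in I_0}\Z\varpi_i$ be the level-zero part of $P_{\mathrm{cl}}=P/\Z\delta$.
It is the weight lattice of the classical subalgebra $\fg_0$, and the form is positive definite on it.
We recall from \cite[Chapter 6]{Kac} that the image in $P_0$ of a real root is a root of $\fg_0$, and that $\cW$ contains translations $\tau_\beta$, indexed by a lattice of full rank in $\R\otimes P_0$, such that
\begin{equation}\label{eq:translation}
 \tau_\beta(\nu)=\nu-(\nu,\beta)\delta\qquad\text{for $\nu\in P$ of level zero.}
\end{equation}

Put $q_i=q^{(\alpha_i,\alpha_i)/2}$, and choose $D\in\Z_{>0}$ such that every $q_i$ is an integer power of $q_s=q^{1/D}$.
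The algebra $U=U_q'(\fg)$ is generated over $\Q(q_s)$ by $e_i,f_i$ ($i\in I$) and $q^h$ ($h\in D^{-1}P_{\mathrm{cl}}^*$).
With $t_i=q^{(\alpha_i,\alpha_i)h_i/2}$, its coproduct is given on divided powers by
\begin{equation}\label{eq:coproduct}
\begin{split}
 \Delta(e_i^{(n)})&=\sum_{k=0}^n q_i^{k(n-k)}e_i^{(k)}\otimes t_i^{-k}e_i^{(n-k)},\\
 \Delta(f_i^{(n)})&=\sum_{k=0}^n q_i^{k(n-k)}t_i^{n-k}f_i^{(k)}\otimes f_i^{(n-k)},
\end{split}
\end{equation}
and $\Delta(q^h)=q^h\otimes q^h$.

By a \textit{module} we mean a finite-dimensional $U$-module $M$ that is the sum of its weight spaces $M_\nu$ ($\nu\in P_0$).
For a nonzero scalar $a$, the module $M_a$ is the space $M$ with $e_0$ and $f_0$ acting as $ae_0$ and $a^{-1}f_0$, and the other generators acting as before.
A vector $v\in M_\lambda$ is a \textit{top vector} if it is a basis of $M_\lambda$ and all weights of $M$ lie in $\lambda-\sum_{i\in I_0}\Z_{\geq0}\alpha_i$.
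In that case we define a linear functional $\phi_M$ on $U$ by
\[ Xv\in\phi_M(X)v+\sum_{\nu\neq\lambda}M_\nu\qquad(X\in U). \]
It is unchanged if $M$ is replaced by its composition factor containing the weight $\lambda$.

For a transcendental number $\xi\in(0,1)$, the substitution $q_s\mapsto\xi$ embeds $\Q(q_s)$ in $\R$.
By \textit{working at $\xi$} we mean extending scalars along this embedding.
Then $U$ is a real algebra and $q$ is a real number with $0<q<1$.

\subsection{Crystal pseudobases}

For a module $M$, $i\in I$ and $k\geq0$, put $M^{i,k}=\{u\in M\mid e_iu=0,\ t_iu=q_i^ku\}$.
Then $M=\bigoplus_{0\leq n\leq k}f_i^{(n)}M^{i,k}$.
The Kashiwara operators $\te_i,\tf_i$ and the reflection operator $S_i$ are defined by
\[ \te_i(f_i^{(n)}u)=f_i^{(n-1)}u,\qquad \tf_i(f_i^{(n)}u)=f_i^{(n+1)}u,\qquad S_i(f_i^{(n)}u)=f_i^{(k-n)}u \]
for $u\in M^{i,k}$ and $0\leq n\leq k$, where $f_i^{(-1)}=0$.
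The involution $S_i$ maps $M_\nu$ onto $M_{s_i\nu}$, and on each weight space it is a power of $\te_i$ or of $\tf_i$.

Let $A\subset\Q(q_s)$ be the local ring at $q_s=0$.
A \textit{crystal lattice} of $M$ is the $A$-span $L$ of a basis of weight vectors, provided that it is preserved by all $\te_i$ and $\tf_i$.
We write $\ol L=L/q_sL$, and $\ol u$ for the class of $u\in L$.
A subspace of $\ol L$ is called \textit{stable} if it is spanned by weight vectors and preserved by all $\te_i$ and $\tf_i$.

\begin{Def}[\cite{KKMMNN}]
A \textit{crystal pseudobase} of $M$ consists of a crystal lattice $L$ and a set $B=B'\sqcup(-B')$, where $B'$ is a $\Q$-basis of $\ol L$ made of weight vectors, such that for all $i\in I$:
\begin{enumerate}
\item[(a)] $\te_i$ and $\tf_i$ map $B$ into $B\cup\{0\}$;
\item[(b)] for $b,b'\in B$, the equalities $\tf_ib=b'$ and $\te_ib'=b$ are equivalent.
\end{enumerate}
\end{Def}

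\subsection{Polarization}

Let $\psi$ be the involutive anti-automorphism of $U$ with
\[ \psi(q^h)=q^h,\qquad \psi(e_i)=q_i^{-1}t_i^{-1}f_i,\qquad \psi(f_i)=q_i^{-1}t_ie_i. \]
A bilinear pairing of two modules is \textit{admissible} if $(Xu,u')=(u,\psi(X)u')$ for all $X\in U$.
An admissible pairing of $M$ with $N$ is also an admissible pairing of $M_{1/a}$ with $N_a$.
Since $\Delta\psi=(\psi\otimes\psi)\Delta$, the tensor product of two admissible pairings is admissible.

Distinct weight spaces are orthogonal for an admissible form on $M$.
Hence, if $v$ is a top vector with $(v,v)=1$, then
\begin{equation}\label{eq:state}
 (Xv,Yv)=\phi_M\big(\psi(X)Y\big)\qquad(X,Y\in U).
\end{equation}

A \textit{prepolarization} is a symmetric admissible form, and we write $\normsq{u}=(u,u)$.
Order $\Q(q_s)$ by calling a function positive if it takes positive values at all small $q_s>0$.
A \textit{polarization} is a prepolarization that is positive definite for this order.
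By Sylvester's criterion, this is the same as being positive definite at every sufficiently small transcendental $\xi$.

For any prepolarization, $u\in M^{i,k}$, $u'\in M^{i,k'}$, $0\leq n\leq k$ and $0\leq n'\leq k'$, the commutation relation between $e_i$ and $f_i$ gives
\begin{equation}\label{eq:string}
 (f_i^{(n)}u,f_i^{(n')}u')=\delta_{kk'}\delta_{nn'}\,q_i^{n(k-n)}\qbinom{k}{n}_i\,(u,u').
\end{equation}
The coefficient $q_i^{n(k-n)}\qbinom{k}{n}_i$ lies in $1+q_sA$ and is invariant under $n\mapsto k-n$.
In particular,
\begin{equation}\label{eq:isometry}
 \text{each $S_i$ preserves every prepolarization.}
\end{equation}

\begin{Lem}[cf.\ {\cite[Section 2]{KKMMNN}}]\label{Lem:lattice}
Let $M$ be a module with a polarization.
Then $L=\{u\in M\mid\normsq{u}\in A\}$ is a crystal lattice, and for each $i\in I$,
\begin{equation}\label{eq:Lstring}
 L=\bigoplus_{0\leq n\leq k}f_i^{(n)}\big(L\cap M^{i,k}\big).
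\end{equation}
The polarization induces a positive semidefinite form $(\ ,\ )_0$ on $\ol L$, for which $\te_i$ and $\tf_i$ are adjoint to each other and do not increase norms.
\end{Lem}

\begin{proof}
A sum of nonnegative elements of $\Q(q_s)$ lies in $A$ only if every summand does.
Take an orthogonal basis of weight vectors, scaled so that each $\normsq{u}$ vanishes to order $0$ or $1$ at $q_s=0$.
Then $L$ is the $A$-span of this basis, so $(L,L)\subseteq A$ and $(\ ,\ )_0$ is positive semidefinite.
The same remark on sums, applied to \eqref{eq:string}, gives \eqref{eq:Lstring}.
Thus $L$ is a crystal lattice, and $\ol L$ is the orthogonal sum of the images of the summands in \eqref{eq:Lstring}.
By \eqref{eq:string}, $\te_i$ and $\tf_i$ are mutually inverse isometries between the summands $(k,n)$ and $(k,n+1)$ for $0\leq n<k$.
They kill the summands $(k,0)$ and $(k,k)$ respectively, and the last assertion follows.
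\end{proof}

\subsection{Kirillov--Reshetikhin modules}

Fix $r\in I_0$ for the rest of the paper, and write $W^\ell$ for $W^{r,\ell}$.
Put $m=(\alpha_r,\alpha_r)/2$ if $\fg$ is untwisted, and $m=1$ if $\fg$ is twisted.
The module $W^1$ is Kashiwara's fundamental module $W(\varpi_r)$ \cite{Kas02}, which has a top vector $w_1$ of weight $\varpi_r$.
The KR module $W^\ell$ is the submodule of
\[ W^1_{q^{m(1-\ell)}}\otimes W^1_{q^{m(3-\ell)}}\otimes\cdots\otimes W^1_{q^{m(\ell-1)}} \]
generated by the top vector $w_\ell=w_1^{\otimes\ell}$.
We let $W^0$ be the trivial module, spanned by a vector $w_0$ of norm $1$.

Let $K_\Z$ be the ring of fractions $f/g$ with $f\in\Z[q_s^{\pm1}]$ and $g\in1+q_s\Z[q_s]$.
Let $U_{K_\Z}$ be the $K_\Z$-subalgebra of $U$ generated by the $e_i$, $f_i$ and $q^h$.
We quote the following standard facts.

\begin{Prop}\label{Prop:KR}\
\begin{enumerate}
\item If $k_1\geq\cdots\geq k_n$ are in $D^{-1}\Z$, then $W^1_{q^{k_1}}\otimes\cdots\otimes W^1_{q^{k_n}}$ is generated by its top vector \textup{\cite[Theorem 9.2]{Kas02}}.
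\item $W^\ell$ is simple. It has a nondegenerate prepolarization such that $\normsq{w_\ell}=1$ and $(U_{K_\Z}w_\ell,U_{K_\Z}w_\ell)\subseteq K_\Z$ \textup{\cite[Proposition 3.4.3]{KKMMNN}, \cite[Section 3]{OS08}}.
\item For $\ell=1$, this form is a polarization \textup{\cite{Nak04,BN04}}.
\end{enumerate}
\end{Prop}

\subsection{\texorpdfstring{$q$}{q}-characters}\label{Subsection:qchar}

In this subsection we work at a transcendental $\xi$ and complexify.
The $q$-character $\chi_q(M)$ of a module $M$ is a Laurent polynomial with nonnegative integer coefficients in variables $Y_{j,c}$ ($j\in I_0$, $c\in\C^\times$).
It refines the ordinary character, with $Y_{j,c}$ of weight $\varpi_j$.
If $M$ has a top vector, the monomial of that weight is the \textit{highest monomial} of $M$.
A monomial is \textit{dominant} if it has no negative exponent.
The following holds by \cite{FR99} in untwisted types and by \cite{Her10} in twisted types.\footnote{The generators $e_it_i$ and $t_i^{-1}f_i$ have the coproduct used in \cite{Her10}.}
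\begin{enumerate}
\item[(Q1)] $\chi_q$ is additive on exact sequences and multiplicative on tensor products.
Every simple module has a top vector. Its highest monomial is dominant and determines the module up to isomorphism.
\end{enumerate}
In particular, $\phi_M$ depends only on the highest monomial of $M$.

We label the variables so that passing from $M$ to $M_a$ replaces $Y_{j,c}$ by $Y_{j,ac}$.
(If $\fg$ has twisting order $d>1$ and $\alpha_j$ is long, our $Y_{j,c}$ is thus the variable with parameter $c^d$ in \cite{Her10}.)
After rescaling all parameters by one constant, $W^1$ has highest monomial $Y_{r,1}$.
Then $W^\ell_b$ has highest monomial
\begin{equation}\label{eq:highest}
 Y_{r,bq^{m(1-\ell)}}Y_{r,bq^{m(3-\ell)}}\cdots Y_{r,bq^{m(\ell-1)}}.
\end{equation}

Call $|c|$ the \textit{size} of $Y_{j,c}$.
Following \cite{FM01}, a monomial other than $1$ is \textit{right-negative} if, among the variables occurring in it, those of smallest size all have negative exponents.
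Such a monomial is not dominant.
In a product of right-negative monomials nothing cancels at the smallest size, so the product is right-negative.
\begin{enumerate}
\item[(Q2)] For $b>0$, every monomial of $\chi_q(W^\ell_b)$ other than \eqref{eq:highest} is right-negative and contains a variable of size at most $bq^{m(\ell+1)}$.
\end{enumerate}
This is \cite[Lemma 4.4]{Her06} in untwisted types (see also \cite[Theorem 3.2]{Nak03}), and for twisted types see \cite[Sections 6 and 8]{Her10}.
In the notation of these papers, such a monomial is obtained from \eqref{eq:highest} by multiplying first by $A_{r,bq^{m\ell}}^{-1}$, which gives a right-negative monomial containing $Y_{r,bq^{m(\ell+1)}}^{-1}$, and then by further right-negative monomials $A_{j,c}^{-1}$.

\subsection{A criterion for a crystal pseudobase}

We now return to the field $\Q(q_s)$.

\begin{Prop}\label{Prop:criterion}
Let $M$ be a module with a polarization, and let $L$ be as in Lemma~\ref{Lem:lattice}.
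Let $w\in M$ be a weight vector with $\normsq{w}=1$ and $(U_{K_\Z}w,U_{K_\Z}w)\subseteq K_\Z$.
If every nonzero stable subspace of $\ol L$ contains $\ol w$, then $M$ has a crystal pseudobase.
\end{Prop}

\begin{proof}
Let $B$ be the set of nonzero vectors of $\ol L$ obtained from $\pm\ol w$ by applying finitely many Kashiwara operators.
By adjointness, the orthogonal complement of $B$ is stable.
It does not contain $\ol w$, so it is zero.
Therefore $(\ ,\ )_0$ is positive definite and $B$ spans $\ol L$.

Next, the Kashiwara operators preserve $U_{K_\Z}w$.
Indeed, this module is spanned by weight vectors, and nonzero quantum integers are units of $K_\Z$.
Write a weight vector of $U_{K_\Z}w$ as $u=\sum_{n=0}^{p}f_i^{(n)}u_n$ with $u_n\in M^{i,k_n}$, where $u_n=0$ if $n>k_n$, and $u_p\neq0$.
Then $e_i^{(p)}u=\qbinom{k_p}{p}_iu_p$, so $u_p\in U_{K_\Z}w$, and by induction all $u_n$ lie in $U_{K_\Z}w$.

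Since $K_\Z\subseteq\Z(\!(q_s)\!)$, it follows that $(b,b')_0\in\Z$ for $b,b'\in B$.
Also $0<(b,b)_0\leq1$, because the Kashiwara operators do not increase norms.
Hence $(b,b)_0=1$, and by the Cauchy--Schwarz inequality two elements of $B$ are either orthogonal or equal up to sign.
Thus $B=B'\sqcup(-B')$ for an orthonormal basis $B'$ of weight vectors.
Condition (a) holds by construction.
Condition (b) holds because each of its equalities is equivalent to $(\tf_ib,b')_0=(b,\te_ib')_0=1$.
\end{proof}

\section{Proof of Theorem~\ref{Thm:Main}}

\subsection{Three statements}\label{Subsection:three}

By Proposition~\ref{Prop:KR}\,(3), we can fix $\xi_0\in(0,1)$ such that the form on $W^1$ is positive definite at every transcendental $\xi\in(0,\xi_0)$.
For a given $\ell$, put
\[ M(x)=W^\ell_x\otimes W^\ell_{1/x}. \]

\begin{Prop}\label{Prop:three}
Let $\ell\in\Z_{>0}$. At every transcendental $\xi\in(0,\xi_0)$ the following hold.
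\begin{enumerate}
\item[(P1)] The prepolarization on $W^\ell$ is positive definite.
\item[(P2)] For real $x$ with $q^m<x\leq1$, the module $M(x)$ has a positive definite prepolarization.
\end{enumerate}
In particular, the form on $W^\ell$ over $\Q(q_s)$ is a polarization.
Its crystal lattice $L$ from Lemma~\ref{Lem:lattice} has the following property.
\begin{enumerate}
\item[(P3)] Every nonzero stable subspace of $\ol L$ contains $\ol{w_\ell}$.
\end{enumerate}
\end{Prop}

Together with Proposition~\ref{Prop:KR}\,(2), this verifies the hypotheses of Proposition~\ref{Prop:criterion} for $M=W^\ell$ and $w=w_\ell$.
So Theorem~\ref{Thm:Main} follows from Proposition~\ref{Prop:three}, which we now prove.

\subsection{Two lemmas on tensor products}\label{Subsection:tensor}

In this subsection and the next, we work at a fixed transcendental $\xi\in(0,\xi_0)$.
The two lemmas below are known (compare \cite{Cha02,Nak03,Her06,KKOP}), but they follow quickly from what we have quoted.
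We prove them over $\C$.
Simplicity, generation by a given real vector, and isomorphism of simple modules all descend to $\R$.

\begin{Lem}\label{Lem:simple}
Let $k,\ell\in\Z_{>0}$ and $a,b>0$, and put $c=aq^{m(k-1)}$ and $c'=bq^{m(\ell-1)}$.
If $q^{2m}<c/c'<q^{-2m}$, then $W^k_a\otimes W^\ell_b$ is simple.
\end{Lem}

\begin{proof}
Every variable in the highest monomial of either factor has size at least $\min(c,c')$.
By (Q2), every other monomial of either factor is right-negative and contains a variable of size at most $q^{2m}\max(c,c')$, which is less than $\min(c,c')$.
So the product of a monomial of $\chi_q(W^k_a)$ and a monomial of $\chi_q(W^\ell_b)$ is right-negative unless both are highest.
Hence $\chi_q(W^k_a\otimes W^\ell_b)$ has exactly one dominant monomial, counted with multiplicity.
By (Q1), each composition factor contributes at least one.
\end{proof}

\begin{Lem}\label{Lem:cyclic}
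For $\ell\in\Z_{>0}$, the module $W^{\ell+1}\otimes W^{\ell-1}$ is generated by its top vector.
\end{Lem}

\begin{proof}
We may assume $\ell\geq2$.
Call a tensor product as in Proposition~\ref{Prop:KR}\,(1) \textit{ordered}.
It is generated by its top vector, so by (Q1) it maps onto the simple module with the same highest monomial.

The module $N=W^\ell_{q^{-m}}\otimes W^{\ell-1}$ is simple by Lemma~\ref{Lem:simple}, as $c=c'=q^{m(\ell-2)}$.
It is therefore a quotient of an ordered product in which all exponents are at most $m(\ell-2)$.
Hence $W^1_{q^{m\ell}}\otimes N$ is a quotient of an ordered product, and it is generated by its top vector.
For the same reason $W^1_{q^{m\ell}}\otimes W^\ell_{q^{-m}}$ is generated by its top vector, and so it maps onto $W^{\ell+1}$ by \eqref{eq:highest}.
Tensoring this map with $W^{\ell-1}$ shows that $W^{\ell+1}\otimes W^{\ell-1}$ is a quotient of $W^1_{q^{m\ell}}\otimes N$.
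\end{proof}

\subsection{Proof of (P1) and (P2) in Proposition~\ref{Prop:three}}\label{Subsection:P12}

For $\ell=1$, (P1) holds by the choice of $\xi_0$.
We assume (P1) for some $\ell$, and prove (P2) for $\ell$ and (P1) for $\ell+1$.

All the modules $M(x)$ have the same underlying space and the same top vector $v=w_\ell\otimes w_\ell$, and each element of $U$ acts by a Laurent polynomial in $x$.
Write $\phi_x=\phi_{M(x)}$.

Let $q^m<x\leq1$.
By Lemma~\ref{Lem:simple}, $M(x)$ and $M(1/x)$ are simple.
They have the same highest monomial, so there is a unique isomorphism $R_x\colon M(x)\to M(1/x)$ fixing $v$.
The tensor square $(\ ,\ )$ of the form on $W^\ell$ is a nondegenerate admissible pairing of $M(1/x)$ with $M(x)$.
Hence
\[ (u,u')_x=(R_xu,u') \]
is a nondegenerate admissible form on $M(x)$ with $(v,v)_x=1$.
By \eqref{eq:state},
\begin{equation}\label{eq:gram}
 (Xv,Yv)_x=\phi_x\big(\psi(X)Y\big)\qquad(X,Y\in U).
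\end{equation}
The transposed form is also admissible, so it satisfies the same formula.
As $v$ generates $M(x)$, the form $(\ ,\ )_x$ is symmetric.

Its signature is locally constant in $x$.
To see this, choose $X_1,\dots,X_n\in U$ such that the vectors $X_jv$ form a basis of $M(x_0)$.
They remain a basis of $M(x)$ for $x$ near $x_0$, and their Gram matrix is nonsingular and, by \eqref{eq:gram}, continuous in $x$.
At $x=1$ we have $R_1=\mathrm{id}$, so the form is the tensor square of a positive definite form.
It is therefore positive definite on the whole interval $q^m<x\leq1$, which proves (P2).

Letting $x$ tend to $q^m$ in \eqref{eq:gram}, we obtain
\[ \phi_{q^m}\big(\psi(X)X\big)\geq0\qquad(X\in U). \]
By \eqref{eq:highest}, the module $M'=W^{\ell+1}\otimes W^{\ell-1}$ has the same highest monomial as $M(q^m)$, so $\phi_{M'}=\phi_{q^m}$.
Give $M'$ the tensor product of the prepolarizations of its factors.
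By \eqref{eq:state} and Lemma~\ref{Lem:cyclic}, this form is positive semidefinite.
In particular,
\[ \normsq{u}=\normsq{u\otimes w_{\ell-1}}\geq0\qquad(u\in W^{\ell+1}). \]
The form on $W^{\ell+1}$ is nondegenerate, so it is positive definite.
This completes the induction. \qed

\subsection{Proof of (P3) in Proposition~\ref{Prop:three}}\label{Subsection:P3}

We work over $\Q(q_s)$ again.
Put $\lambda=\ell\varpi_r$.
It has maximal length among the weights of $W^\ell$, and $\ol L_\lambda=\Q\,\ol{w_\ell}$.
Let $N\subseteq\ol L$ be a nonzero stable subspace.
The operators $S_i$ preserve $N$, so its set of weights is $\cW$-invariant.
Choose a weight $\mu$ of $N$ of maximal length that is dominant for $\fg_0$.
It suffices to show that $\mu=\lambda$.

Let $x\in\{1,1/2\}$.
Since $x$ is a unit of $A$, the decomposition \eqref{eq:Lstring} also holds in $W^\ell_x$ and in $W^\ell_{1/x}$.
Kashiwara's tensor product theorem \cite[Theorem 1]{Kas91}, applied to the subalgebra $U_{q_i}(\mathfrak{sl}_2)$ for each $i$, then shows that $L\otimes_AL$ is a crystal lattice of $M(x)$.
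Denote by $S_i^x$ the reflection operator of $M(x)$, and also the operator that it induces on $\ol L\otimes\ol L$.
We keep the symbol $S_i$ for the operator of $W^\ell$.

\begin{Lem}\label{Lem:circle}
For any $i_1,\dots,i_p\in I$, all complex eigenvalues of $S^x_{i_p}\cdots S^x_{i_1}$ on $\ol L\otimes\ol L$ have absolute value $1$.
\end{Lem}

\begin{proof}
The characteristic polynomial of this operator on $M(x)$ has coefficients in $A$.
Its value at $q_s=0$ is the characteristic polynomial on $\ol L\otimes\ol L$.
At a small transcendental $\xi$ we have $q^m<1/2$, so by (P2) and \eqref{eq:isometry} the operator is an isometry of a Euclidean space.
The roots of the polynomial at $q_s=\xi$ thus lie on the unit circle.
Now let $\xi$ tend to $0$.
\end{proof}

\begin{Lem}\label{Lem:step}
For $y\in\cW$ and $i\in I$, we have
\[ S_i^x=x^{-\delta_{i0}\langle h_0,\,y(\mu-\lambda)\rangle}\,S_i\otimes S_i\qquad\text{on }N_{y\mu}\otimes\ol L_{y\lambda}. \]
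\end{Lem}

\begin{proof}
Put $a=\langle h_i,y\mu\rangle$ and $b=\langle h_i,y\lambda\rangle$.
Both $\mu$ and $\lambda$ are dominant, and the image of $y^{-1}\alpha_i$ in $P_0$ is a root of $\fg_0$.
So either $a,b\geq0$ or $a,b\leq0$.

Suppose that $a,b\geq0$.
Then $y\mu+\alpha_i$ is longer than $\mu$ and $y\lambda+\alpha_i$ is longer than $\lambda$, so $\te_i$ kills $N_{y\mu}$ and $\ol L_{y\lambda}$.
By \eqref{eq:Lstring}, elements of these spaces have representatives $u\in L_{y\mu}$ and $u'\in L_{y\lambda}$ that are killed by $e_i$.
Then $e_i$ kills $u\otimes u'$, and $f_i^{(a+1)}u=f_i^{(b+1)}u'=0$.
Only one term of \eqref{eq:coproduct} survives, and in $M(x)$ we get
\[ S_i^x(u\otimes u')=f_i^{(a+b)}(u\otimes u')=x^{-\delta_{i0}(a-b)}\,S_iu\otimes S_iu'. \]
If $a,b\leq0$, we choose $u$ and $u'$ killed by $f_i$ in the same way.
Then $S_i^x(u\otimes u')=e_i^{(-a-b)}(u\otimes u')$, and \eqref{eq:coproduct} gives the same result.
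\end{proof}

Take a translation $\tau_\beta=s_{i_p}\cdots s_{i_1}$ and put $S=S_{i_p}\cdots S_{i_1}$.
Since $\tau_\beta$ acts trivially on $P_0$, the operator $S\otimes S$ preserves the nonzero space $N_\mu\otimes\ol L_\lambda$.
Let $\nu\in P$ be a lift of $\mu-\lambda$, and put $n_j=\langle h_{i_j},s_{i_{j-1}}\cdots s_{i_1}\nu\rangle$.
Applying Lemma~\ref{Lem:step} $p$ times, we find
\[ S^x_{i_p}\cdots S^x_{i_1}=x^{-n}\,S\otimes S\quad\text{on }N_\mu\otimes\ol L_\lambda,\qquad\text{where }n=\sum_{j:\ i_j=0}n_j. \]
By Lemma~\ref{Lem:circle} for $x=1$ and $x=1/2$, the eigenvalues of both $S\otimes S$ and $2^n\,S\otimes S$ on this space have absolute value $1$.
Hence $n=0$.

On the other hand, \eqref{eq:translation} gives
\[ \sum_{j=1}^pn_j\alpha_{i_j}=\nu-\tau_\beta(\nu)=(\mu-\lambda,\beta)\,\delta, \]
and comparing the coefficients of $\alpha_0$ yields $n=(\mu-\lambda,\beta)$.
So $\mu-\lambda$ is orthogonal to a lattice of full rank, and $\mu=\lambda$.
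This proves (P3), and with it Theorem~\ref{Thm:Main}. \qed

\end{document}
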